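\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,9in}]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\tu}{\tilde u}
\newcommand{\ts}{\tilde s}
\newcommand{\e}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[One far-field measurement for almost every direction]{Determination of impedance and sound-hard obstacles by a single far-field measurement for almost every incident direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Fix any wavenumber. We prove that every $C^2$ obstacle in $\R^2$, together with its constant surface impedance, is determined by the far-field pattern of one plane wave, for almost every incident direction. In $\R^3$ we prove the same for every $C^2$ sound-hard obstacle. Nothing is assumed about size, convexity or the number of components, and the exceptional directions do not depend on the competing obstacle. The proof continues the total field and its conjugate to complex positions and directions. A competing boundary that moves with the direction sweeps out a complex hypersurface, which we follow to the far field and show to be flat.
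\end{abstract}
\maketitle

\section{Introduction}

\subsection{The direct and inverse problems}

Let $n\in\{2,3\}$ and $k>0$. An \emph{obstacle} is a nonempty bounded open set $K\subset\R^n$ with $C^2$ boundary and connected exterior $G=\R^n\setminus\overline K$. Lipschitz obstacles, defined in the same way, appear only in the proofs. Given $d\in\Sp^{n-1}$ and a constant $\eta\in\C$ with $\Im\eta\ge0$, the total field $u=u^i+u^s$, with $u^i=e^{ikx\cdot d}$, is the unique solution of
\begin{equation}\label{direct}
\Delta u+k^2u=0\ \text{ in }G,\qquad \partial_\nu u+\eta u=0\ \text{ on }\partial K,\qquad \partial_ru^s-iku^s=o(r^{\frac{1-n}2}).
\end{equation}
Here $\nu$ points into $G$ and $r=|x|\to\infty$; see \cite{CK,McL}. The obstacle is \emph{sound-hard} if $\eta=0$. The far-field pattern is defined by
\[
u^s(r\omega)=e^{ikr}r^{\frac{1-n}2}\big(u^\infty_{K,\eta}(\omega,d)+O(1/r)\big),\qquad\omega\in\Sp^{n-1}.
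\]
Schiffer's problem for \eqref{direct} asks whether $u^\infty_{K,\eta}(\cdot,d)$, for one $k$ and one $d$, determines $(K,\eta)$.

\subsection{Statement of the main uniqueness results}

\begin{thm}\label{T1}
Let $k>0$, let $K\subset\R^2$ be an obstacle and let $\Im\eta_0\ge0$. There is a null set $\mathcal E\subset\Sp^1$, depending only on $k,K,\eta_0$, with the following property. If $d\notin\mathcal E$, if $K'$ is any obstacle with any constant impedance $\eta$, $\Im\eta\ge0$, and if
\[
u^\infty_{K',\eta}(\cdot,d)=u^\infty_{K,\eta_0}(\cdot,d),
\]
then $K'=K$ and $\eta=\eta_0$.
\end{thm}

\begin{thm}\label{T2}
Let $k>0$ and let $K\subset\R^3$ be an obstacle. There is a null set $\mathcal E\subset\Sp^2$, depending only on $k$ and $K$, such that for $d\notin\mathcal E$ the only obstacle $K'$ with $u^\infty_{K',0}(\cdot,d)=u^\infty_{K,0}(\cdot,d)$ is $K$.
\end{thm}

\begin{rem}
If $K$ is a disk or a ball, rotation invariance shows that every direction works. In general we do not claim that $\mathcal E$ is empty. We give no stability rate, and we do not treat $\eta\ne0$ in $\R^3$.
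\end{rem}

\begin{rem}
Arbitrary variable impedances cannot be admitted. Let $\Im\eta_0>0$, take any $d$, and push $\partial K$ slightly outwards near a point where $u\ne0$. With the impedance $-\partial_\nu u/u$, the new obstacle is absorbing and has the same far-field pattern.
\end{rem}

\subsection{Discussion of earlier work and of the method}

One wave determines small sound-soft obstacles \cite{CS}, and determines sound-soft obstacles locally \cite{SU}. These results use lower bounds for Dirichlet eigenvalues that have no counterpart for \eqref{direct}. Other single-measurement results rely on special geometry. Reflection arguments treat polygons and polyhedra: see \cite{AR,CY}, then \cite{EY} for sound-hard polyhedra and \cite{HV} for impedance polygons. Non-analytic boundaries are exploited in \cite{HNS}. Our starting point is the paper of Diao, Liu and Tao \cite{DLT} on the stable recovery of a convex polygon and its constant impedance. Its sequel \cite{DLT2} covers non-convex polytopes.

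H.~Liu \cite{Liu} showed that a \emph{given pair} of sound-soft obstacles is almost surely distinguished by one random wave. There the exceptional set depends on both obstacles, and there are uncountably many competitors to exclude. Removing this dependence is the point of Theorems \ref{T1} and \ref{T2}. Unconditional uniqueness has been announced, for example in \cite{GL}, but \cite{DLT2} still treats the general problem as open, and we use no such claim.

Suppose that a competitor exists for many directions. Its boundary either moves with $d$ or stays fixed. A moving boundary lies on a complex hypersurface in the variables $(x,d)$, on which both $u$ and its conjugate satisfy a boundary condition. Hartogs' theorem carries this hypersurface to the far field. A harmonic measure estimate then leads it to the forward direction, unless the incident wave satisfies the condition by itself. To conclude that it is flat, we use the Stokes phenomenon for Hankel functions when $n=2$, and the two rulings of the complex sphere when $n=3$.

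Several ingredients are borrowed. Lemma \ref{basic}(b) is the uniqueness theorem of Kirsch and Kress \cite{KK}. Lemmas \ref{cont} and \ref{hartogs} are versions of classical arguments of Hartogs and Lelong. Inequality \eqref{kolm} is Kolmogorov's weak-type estimate. The disk in Proposition \ref{fix2} is a form of the scattering support \cite{KS}, and complex directions are used in Proposition \ref{hull} as in Ikehata's enclosure method \cite{Ik}.

Section \ref{S2} sets up the continuation and Section \ref{S3} the passage to the far field. Sections \ref{S4} and \ref{S5} exclude moving boundaries. The last two sections prove the theorems.

\section{Holomorphic continuation in the incident direction}\label{S2}

Fix $(K,\eta_0)$, with $\eta_0=0$ if $n=3$, and write $u$, $s=u^s$, $A=u^\infty$ for its fields. The dot product on $\C^n$ is bilinear and $|\cdot|$ is the Hermitian norm. \emph{Non-null} means of positive outer measure. For analytic sets we refer to \cite{Ch}.

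\subsection{Auxiliary results on scattering}

\begin{lem}\label{basic}
\textup{(a)} For a Lipschitz obstacle and a point $x$ in its exterior, the vectors $(u,\nabla u)(x,d)$, $d\in\Sp^{n-1}$, span $\C^{n+1}$.

\textup{(b)} Two Lipschitz obstacles with given constant impedances coincide if their far-field patterns agree for a non-null set of directions.

\textup{(c)} If $x\in\partial K$, then $u(x,\cdot)\not\equiv0$.

\textup{(d)} $A(d,d)\neq0$, and $\Im A(d,d)>0$ if $n=3$.
\end{lem}

\begin{proof}
(a) By Runge approximation, combinations of plane waves approximate zero near the obstacle and any prescribed solution near $x$. Their scattered fields tend to zero.

(b) By analyticity the patterns agree for all $d$, so the total fields agree in the unbounded component of the common exterior. If the obstacles differ, this component is bordered by a piece of one boundary lying in the exterior of the other obstacle. The boundary condition there contradicts (a).

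(c) Otherwise, by Runge approximation, the radiating solution of $(\Delta+k^2)v=f$ with the homogeneous boundary condition vanishes at $x$ for all $f\in C_c^\infty(G)$. By density and $H^2$ regularity this holds for all $f\in L^2(G)$ of bounded support. But every $H^2$ function of bounded support satisfying the boundary condition is such a solution.

(d) This is the optical theorem, given that $A(\cdot,d)\not\equiv0$. The latter holds because $ik\,\nu\cdot d+\eta_0$ cannot vanish on all of $\partial K$.
\end{proof}

\begin{lem}\label{ray}
Let $w$ be a radiating solution outside a disk in $\R^2$. Either $w$ is odd in $x_2$, or $w(t,0)\sim c\,t^{-j-1/2}e^{ikt}$ as $t\to+\infty$, with $c\ne0$ and an integer $j\geq0$.
\end{lem}

\begin{proof}
In polar coordinates, $w\sim e^{ikr}\sum f_j(\varphi)r^{-j-1/2}$ with $2ikjf_j=f_{j-1}''+(j-\frac12)^2f_{j-1}$. If every $f_j(0)$ vanishes, so do all even derivatives of $f_0$ at $0$. Then $f_0$ is odd, and Rellich's lemma applies.
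\end{proof}

\subsection{A common domain of continuation}

Let $Q=\{d\in\C^n:d\cdot d=1\}$. Problem \eqref{direct} makes sense for $d\in Q$, and $s$ is holomorphic in $d$. Green's formula gives
\begin{equation}\label{rep}
s(x,d)=\big\langle\mu_d,\ \Phi\big(\sqrt{(x-p)\cdot(x-p)}\big)\big\rangle ,
\end{equation}
where $\Phi(t)=H_0^{(1)}(kt)$ for $n=2$ and $\Phi(t)=e^{ikt}/t$ for $n=3$. Here $\mu_d$ is a distribution of order one in $p$, supported on a fixed sphere, of norm at most $Ce^{C|d|}$. Formula \eqref{rep} continues $s$ to complex $x$, and $A$ to $Q\times Q$. Put
\[
\tu(x,d)=\overline{u(\bar x,\bar d)}=e^{-ikx\cdot d}+\ts(x,d).
\]
Then $\ts$ has a representation \eqref{rep} with a distribution $\tilde\mu_d$ and the incoming kernel. A \emph{frame} is a coordinate system $x=a+Oy$ with $a\in\C^n$ and $O$ complex orthogonal. In any frame, \eqref{rep} with the root asymptotic to $|y|$ defines a radiating solution for large real $y$. Its far-field pattern is $A(O\omega,d)e^{ika\cdot O\omega}$.

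Consider germs, at points of $\C^n$, of pairs of functions holomorphic on $U\times Q$, where $U$ is a neighbourhood of the point. Let $M$ be the connected component of this space of germs that contains the germs of $(u,\tu)$ on $G$. It is a second countable complex manifold spread over $\C^n$, and $u,\tu$ are holomorphic on $M\times Q$. Let $X\supset G$ be the component of the part of $M$ over $\R^n$. Complex conjugation acts on $M\times Q$, exchanging $u$ and $\tu$ and fixing $X\times\Sp^{n-1}$.

\begin{lem}\label{cont}
For almost every $d\in\Sp^{n-1}$ the following holds. If $V\subset\R^n$ is a domain containing the exterior of a ball, and $u(\cdot,d)$ continues from infinity to a solution in $V$, then $V$ lifts to $X$. In particular all the fields $u(\cdot,d')$ continue to $V$.
\end{lem}

\begin{proof}
Take a point $q\in X$ with rational coordinates and expand $u=\sum j_m(t)Y_m(d)$ about it. Here $t$ is the distance to $q$, $Y_m(d)$ is a spherical harmonic of degree $m$, and the radial factors satisfy $j_m(t)=t^m(1+O(1/m))$. The radius $R(d)$ of the largest ball to which the germ continues is given by $-\log R=\limsup m^{-1}\log\|Y_m\|_{L^2}$.

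The functions on the right are plurisubharmonic on $Q$ and locally uniformly bounded above. Also $R$ has a positive lower bound on $Q$. So the upper regularization of $-\log R$ is a constant $-\log R_q$, possibly $-\infty$. By \cite{BT}, $R=R_q$ outside a pluripolar set, which meets $\Sp^{n-1}$ in a null set. By Hartogs' lemma the series converges locally uniformly for $t<R_q$, $d\in Q$. Hence the ball of radius $R_q$ lifts to $X$.

Discard these countably many null sets. Discard also those $d$ for which $u(\cdot,d)$ has the same germ at two different points of $X$ over one rational point. Now consider the points of $X$ over $V$ at which $u(\cdot,d)$ has the germ of the given continuation. They form a nonempty open set that projects injectively to $V$. Its image is closed in $V$, because $R(d)=R_q$ at its rational points. So the image is $V$.
\end{proof}

From now on all real directions are taken outside the null set of Lemma \ref{cont}.

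\begin{lem}\label{hartogs}
Let $B$ be a connected complex manifold and $Z\subset B\times\C$ an irreducible analytic hypersurface that is not a union of lines $\{b\}\times\C$. Then the projection of $Z$ is dense in $B$.
\end{lem}

\begin{proof}
Otherwise some coordinate ball meets the projection and also contains an open set that misses it. Over this ball write $Z=\{f=0\}$. Fix $t_0\in\C$. On the connected set $\{b:f(b,t_0)\ne0\}$, let $R(b)$ be the radius of convergence of $1/f(b,\cdot)$ at $t_0$. By Hartogs' theorem $-\log R$ is plurisubharmonic or identically $-\infty$. It is $-\infty$ on an open set, hence everywhere. As $t_0$ is arbitrary, $Z$ is a union of lines over the ball, and so everywhere by irreducibility.
\end{proof}

For $n=2$ we apply this lemma through $Q=\C/2\pi\mathbb Z$. For $n=3$ the quadric $Q$ has two rulings by complex lines, exchanged by conjugation. We apply the lemma to the lines of one ruling, including the parameter of the line in the base.

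\subsection{Walls and their complexifications}

\begin{defn}
A \emph{wall} for $d\in\Sp^{n-1}$ is a connected piece of $C^2$ hypersurface in $X$ on which $\partial_\nu u(\cdot,d)+\eta u(\cdot,d)=0$ for some constant $\eta$. A \emph{competitor} for $d$ is a pair $(K',\eta)\neq(K,\eta_0)$ with far-field pattern $A(\cdot,d)$. When $n=3$ we require $\eta=0$ in both cases. The \emph{regular part} of $\partial K'$ is the set of points across which the total field of $K'$ continues.
\end{defn}

By Lemma \ref{cont}, the exterior $G'$ of a competitor lifts to $X$, and the regular part consists of walls. On a wall $u\not\equiv0$, by uniqueness in the Cauchy problem, and both $v=u$ and $v=\tu$ satisfy
\begin{equation}\label{wall}
v\,(v_{\nu\tau}-\kappa v_\tau)=v_\nu v_\tau\quad(n=2),\qquad v_\nu=0\quad(n=3).
\end{equation}
Here $\tau$ is the unit tangent, $\kappa$ the curvature, and $v_{\nu\tau}=\nu\cdot(\nabla^2v)\tau$. The first identity says that $v_\nu/v$ is constant.

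Let $W\not\equiv0$ be a polynomial in $u,\tu$ and their $x$-derivatives, homogeneous in $u$ and in $\tu$. It will be chosen later. An irreducible component $Z\subset M\times Q$ of $\{W=0\}$ is a \emph{carrier} if its fibre $Z_d$ contains a wall for $d$, for a non-null set of $d$. It is \emph{fixed} if $Z=Z_0\times Q$, and \emph{moving} otherwise. The components are countable and locally finite. Therefore:
\begin{equation}\label{cover}
\parbox{0.85\textwidth}{for almost every $d$, each wall in $\{W(\cdot,d)=0\}$ has a dense open subset made of walls that lie in carriers.}
\end{equation}
Let $N$ denote the $x$-gradient of a local reduced equation of $Z$.

\begin{lem}\label{carrier}
A carrier $Z$ is invariant under conjugation. On it, $N\cdot N\not\equiv0$ and $u\tu\not\equiv0$, and $u,\tu$ satisfy \eqref{wall} along the fibres, with $\nu=N/\sqrt{N\cdot N}$. If $n=3$ and $Z$ is moving, it is not a union of lines of either ruling.
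\end{lem}

\begin{proof}
Let $Y\subset Z$ be a countable union of locally closed analytic sets of lower dimension. Then $\dim Y_d\le n-2$ for almost every real $d$, so $Y_d$ contains no wall. We have $N\not\equiv0$, since otherwise $Z$ would lie over a proper analytic subset of $Q$. Put the singular points and the zeros of $N$ into $Y$. Near the remaining points of a wall, $Z_d$ is the complexification of the wall and has all the properties in question. So neither \eqref{wall} nor the intersection with the conjugate of $Z$ can define a subset of lower dimension. Finally, a conjugation-invariant union of lines of one ruling is also a union of lines of the other, and is therefore fixed.
\end{proof}

We shall show that a moving carrier has flat fibres and that, at its points,
\begin{equation}\label{mirror}
\omega\mapsto N\cdot(\omega-d)\,A(\omega,d)\,e^{ikx\cdot\omega}\quad\text{is odd under reflection in }N^\perp .
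\end{equation}
These are holomorphic conditions, so it suffices to check them on an open subset of $Z$. For real $x,d,N$, condition \eqref{mirror} says that $(\partial_\nu-ik\,\nu\cdot d)s$ is odd near infinity about $x+N^\perp$. We then call this line or plane a \emph{mirror} for $d$.

\section{Propagation of a moving boundary to the far field}\label{S3}

Let $\Sigma=\{|r|>R_0,\ |\arg r|<7\pi/8\}$ if $n=2$, and $\Sigma=\{|r|>R_0\}$ if $n=3$. Let $\Omega$ be a thin neighbourhood of $\Sp^{n-1}$ in $Q$. For large $R_0$, \eqref{rep} maps $\mathcal S=\Sigma\times\Omega$ locally biholomorphically into $M$, with $x=r\omega$. Put
\[
g=k(x\cdot d-r)=kr(\omega\cdot d-1),\qquad E=e^{ig}.
\]
Call a holomorphic function on $\mathcal S\times Q$ \emph{slow} if it and each of its $x$-derivatives have a bound $Ce^{C|d|}$. Slow functions form an algebra containing $\omega$, $d$, $e^{-ikr}s$ and $e^{ikr}\ts$. Moreover $u^i=e^{ikr}E$.

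Let $\e=se^{-ikx\cdot d}$ and $\tilde\e=\ts e^{ikx\cdot d}$. By Lemma \ref{basic}(d) there is $\delta_0>0$ such that, for $d$ near $\Sp^{n-1}$, $|\omega-d|<\delta_0$ and $|r|$ large,
\begin{equation}\label{asym}
\begin{aligned}
|\e|&\asymp|r|^{\frac{1-n}2}e^{\Im g},&\frac{\nabla u}u&=ik\Big(d+\frac{\e}{1+\e}\big(\omega-d+O(1/r)\big)\Big),\\
|\tilde\e|&\asymp|r|^{\frac{1-n}2}e^{-\Im g},&\frac{\nabla\tu}{\tu}&=-ik\Big(d+\frac{\tilde\e}{1+\tilde\e}\big(\omega-d+O(1/r)\big)\Big).
\end{aligned}
\end{equation}

Let $Z$ be a moving carrier. By Lemmas \ref{hartogs} and \ref{carrier}, its preimage in $\mathcal S\times Q$ is nonempty. Fix an irreducible component $Z'$ of this preimage. Lemma \ref{hartogs} also applies to $Z'$, and to its components over any smaller base.

\begin{lem}\label{dich}
At least one of the following holds.
\begin{enumerate}
\item[(I)] The function $v=u^i$ satisfies \eqref{wall} on $Z$.
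\item[(II)] There is a slow function $c$, not identically zero on $Z'$, with $|c|\le Ce^{C|d|-|\Im g|}$ on $Z'$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that a finite sum $\sum c_jE^j$ vanishes on $Z'$, with slow coefficients not all zero on $Z'$. Let $c_p$ and $c_q$ be the lowest and highest coefficients not zero on $Z'$. Then $|c_q|\le Ce^{C|d|}/|E|$ where $|E|\ge1$, and $|c_p|\le Ce^{C|d|}|E|$ where $|E|\le1$. So (II) holds with $c=c_pc_q$.

Up to a power of $e^{ikr}$, $W$ is a sum $\sum c_jE^j$. If (II) fails, a nonzero slow function therefore vanishes on $Z'$. Not all its $x$-derivatives vanish on $Z'$, because the projection of $Z'$ to $Q$ has interior. Thus some slow $H$ vanishes on $Z'$ while $\nabla_xH$ does not. Write \eqref{wall} for $v=u$ with $N=\nabla_xH$, and clear the powers of $N\cdot N$ and $e^{ikr}$. We obtain a polynomial in $E$ with slow coefficients, all of which must vanish on $Z'$. The vanishing of the leading one is (I).
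\end{proof}

Let $\Lambda_\rho=\{r:|\arg(r-\rho)|<3\pi/4\}$. It is essential that this sector is wider than a half-plane.

\begin{prop}\label{key}
Assume \textup{(II)} and let $\delta>0$. For all large $\rho$ the following holds. Let $\mathcal C\subset Z'$ be an irreducible closed analytic curve on which $\omega$ is constant, containing a point $p_0$ with $r\in\Lambda_\rho$ and $c\ne0$. Then $\mathcal C$ contains a point with $r\in\Lambda_\rho$ and $|\omega\cdot d-1|<\delta|d|$.
\end{prop}

\begin{proof}
Otherwise $|g|\ge k\delta|r||d|$ over $\Lambda_\rho$. Since $|r|\ge\rho/\sqrt2$ there, for large $\rho$ we get
\[
\log|c|\le C+\tfrac18|g|-|\Im g| .
\]
Work on the normalization of $\mathcal C$ and put $t_0=|g(p_0)|$. For $t>t_0$, the component of $\{r\in\Lambda_\rho,\ |g|<t\}$ containing $p_0$ is relatively compact. Let $\sigma_t$ be its harmonic measure at $p_0$, and let $m(t)=\sigma_t\{|g|=t\}$. The maximum principle gives $\sigma_t\{|g|\ge t'\}\le m(t')$ for $t_0<t'<t$. As $\log|c|$ is subharmonic,
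\[
\int|\Im g|\,d\sigma_t\le C_1+\frac18\int|g|\,d\sigma_t\le C_2+\frac18\int_{t_0}^tm .
\]
Next, $|g|^2=\Re(g^2)+2(\Im g)^2$ and $\Re(g^2)$ is harmonic. Hence
\begin{equation}\label{kolm}
t\,m(t)\le t_0+2\int|\Im g|\,d\sigma_t .
\end{equation}
Thus $t\,m(t)\le C_3+\frac14\int_{t_0}^tm$, and Gronwall's inequality gives $m(t)=O(t^{-3/4})$. The harmonic function $\Re\big((r-\rho)^{2/3}\big)$ is positive at $p_0$, vanishes over $\partial\Lambda_\rho$, and is $O(t^{2/3})$ where $|g|=t$. Its value at $p_0$ is therefore $O(t^{2/3-3/4})$. Letting $t\to\infty$ gives a contradiction.
\end{proof}

\section{Analysis of impedance walls in the plane}\label{S4}

In this section $n=2$, $L=\log u$ and $\tilde L=\log\tu$.

\subsection{The forward direction}

For $d\in Q$, an \emph{impedance curve} is an irreducible closed analytic curve in $\mathcal S$ on which $N\cdot N\not\equiv0$, $u\tu\not\equiv0$, and both $u$ and $\tu$ satisfy \eqref{wall}. On it $\nu\cdot\nabla L=-\eta$ and $\nu\cdot\nabla\tilde L=-\tilde\eta$, with constants $\eta,\tilde\eta\in\C$ determined up to a common sign.

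\begin{lem}\label{forward}
There are $\rho,\delta>0$ such that, for $d$ within $\delta$ of $\Sp^1$, an impedance curve through a point with $|r|>\rho$, $|\arg r|<3\pi/4$, $|\omega-d|<\delta$ lies in a line parallel to $d$.
\end{lem}

\begin{proof}
\emph{Step 1: the tangent is almost constant.} Work in the zone $|r|>\rho'$, $|\omega-d|<\delta_0$. At each point, $\e$ or $\tilde\e$ is $O(|r|^{-1/2})$. By \eqref{asym}, a normal with $|N|=1$ satisfies $k^2(N\cdot d)^2+\eta^2N\cdot N=O(|r|^{-1/2})$, or the same with $\tilde\eta$. The norms of these quadratic forms are bounded below independently of $\eta,\tilde\eta$. So the tangent is always close to one of four directions. Along any path in the zone, on the normalized curve, it therefore varies by $O(\rho'^{-1/4})$. As the curve is closed, we can follow it above any path in one of its tangent lines while we stay in the zone. The deviation is $O(\rho'^{-1/4})$ times the length.

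\emph{Step 2: limits at large scale.} Take points $x_j$ on impedance curves in the zone, with $|r_j|\to\infty$, and rescale by $|r_j|^{-1}$. Suppose that the points converge inside the zone, that the directions converge to $d$, and that the tangent lines converge to a line $\ell$ with $N\cdot d\ne0$. We claim that $\Im g$ cannot change sign on the component of $\ell$ in the zone through the limit point.

Indeed, $(N\cdot\nabla L)/(N\cdot\nabla\tilde L)$ is constant on each curve. By \eqref{asym} it tends to $-N\cdot\omega/N\cdot d$ where $\Im g>0$, and to the reciprocal where $\Im g<0$. On $\ell$ we have $N\cdot\omega=a/r$ with $a$ constant and $r$ non-constant. If $a\ne0$, the limit is not constant. If $a=0$, it takes both values $0$ and $\infty$. This proves the claim.

\emph{Step 3: reduction to $\eta=\tilde\eta=0$.} Use the coordinates $\xi=x\cdot d$, $\zeta=x\cdot d^\perp$. Since $g=0$ where $\omega=d$, Step 2 shows that the slope $d\zeta/d\xi$ at the given point is as small as we wish if $\rho$ is large and $\delta$ small. By Step 1 we can follow the curve to infinity above the ray $\xi=t\xi_0$, $t\geq1$, and the slope has a small limit $m$. If $m\ne0$, then $g$ is a nonzero multiple of $\xi$ on the line $\zeta=m\xi$. Its imaginary part changes sign in the sector, contrary to Step 2. So $m=0$.

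Where $\Im g\le0$, \eqref{asym} gives $-\eta=ik\,\nu\cdot d+O(|\xi|^{-3/2}(1+|\zeta|))$. If such points occur arbitrarily far out, then $\eta=0$. The same applies to $\tilde\eta$ where $\Im g\ge0$. So eventually $\zeta'=O(|\xi|^{-3/2}(1+|\zeta|))$, and $\zeta$ has a finite limit $\zeta_\infty$. Then $g$ is bounded, both $\e$ and $\tilde\e$ tend to zero, and $\eta=\tilde\eta=0$.

\emph{Step 4: a third solution.} Put $y=\zeta-\zeta_\infty$. The curve satisfies $y'=u_y/u_\xi$. The expansion of $H_0^{(1)}$ holds for $-7\pi/8\le\arg\xi\le7\pi/4$, so the right side is $O(|\xi|^{-3/2})$ there for bounded $y$. Hence $y(\xi)$ continues to this sector for large $|\xi|$ and tends to zero. The identity $\tu_y=y'\tu_\xi$ continues with it.

Let $v$ be given by \eqref{rep} with the outgoing kernel and the distribution $\tilde\mu_d$. It is not zero, since the Fourier transform of $\tilde\mu_d$ is not zero on the circle of radius $k$. We have
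\[
H_0^{(2)}(t)=H_0^{(1)}(te^{-i\pi})-2H_0^{(1)}(t).
\]
So on $\arg\xi=3\pi/2$ we get $\tu=-2v+O(e^{-k|\xi|})$, also after differentiation. The function $e^{-ik\xi}(v_y-y'v_\xi)$ is thus bounded in a sector wider than $\pi$ and decays exponentially on an interior ray. By the Phragm\'en--Lindel\"of theory it vanishes. Hence $v_y=y'v_\xi$ on the curve.

\emph{Step 5: parity of exponents.} As $\xi\to+\infty$, we have $v\sim e^{ik\xi}\sum v_j(y)\xi^{-j-1/2}$, where
\[
v_j''=ik(2j-1)v_{j-1}-(j-\tfrac12)(j-\tfrac32)v_{j-2}.
\]
Lemma \ref{ray}, applied to $v$ and $v_y$, shows that there is a first nonzero $v_l$. It is affine. It is even constant, because $v_y=y'v_\xi$ and $y'\to0$. So $\partial_y(v_y/v_\xi)=(2l+1)/\xi+O(\xi^{-2})$, and
\begin{equation}\label{parity}
y'-\Big(\frac{2l+1}\xi+O(\xi^{-2})\Big)y=\frac{v_y}{v_\xi}(\xi,0).
\end{equation}
The right side has an expansion in integer powers of $\xi$.

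Suppose $s_y(\xi,0)\not\equiv0$. By Lemma \ref{ray}, $(u_y/u_\xi)(\xi,0)\sim b\,\xi^{-p-1/2}$ with $b\ne0$ and an integer $p\ge1$. From $y'=(u_y/u_\xi)(\xi,0)+O(\xi^{-3/2})y$ we get $y'\sim b\,\xi^{-p-1/2}$ and $y\sim b\,\xi^{1/2-p}/(\frac12-p)$. The left side of \eqref{parity} is then asymptotic to
\[
b\Big(1+\frac{2l+1}{p-1/2}\Big)\xi^{-p-1/2},
\]
which is impossible. So $s_y(\xi,0)\equiv0$. Then $y'=O(\xi^{-3/2})y$ and $y\to0$, which gives $y\equiv0$.
\end{proof}

\subsection{Elimination of the impedance}

\begin{lem}\label{W2}
One can choose $W\not\equiv0$ that vanishes on every wall.
\end{lem}

\begin{proof}
Write $\tau=(\cos\gamma,\sin\gamma)$ and $\nu=\tau^\perp$. Define binary forms in $\tau$, of degrees three and five, by
\[
F=L_{\nu\tau}\tilde L_\tau-\tilde L_{\nu\tau}L_\tau,\qquad P=L_\tau\,\tau\cdot\nabla_xF+L_{\nu\tau}\partial_\gamma F,\qquad \tilde P=\tilde L_\tau\,\tau\cdot\nabla_xF+\tilde L_{\nu\tau}\partial_\gamma F.
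\]
On a wall, $L_{\nu\tau}=\kappa L_\tau$ and $\tilde L_{\nu\tau}=\kappa\tilde L_\tau$. So $F=0$, and differentiation along the wall gives $P=\tilde P=0$. Let $W$ be the resultant of $(u\tu)^2F$ and $(u\tu)^4(P+\lambda\tilde P)$. We show that $W\not\equiv0$ for some $\lambda\in\C$.

Fix real $d$ and $\omega$ with $|\omega-d|$ small and positive, and let $r\to\infty$ with $\arg r=-\pi/2$. Then $\e$ is exponentially large, $\tilde\e$ is exponentially small, and
\[
rF\to-k^2(\nu\cdot\omega)(\tau\cdot\omega)(\tau\cdot d).
\]
Near such a point $F$ has three simple non-isotropic roots, none parallel to $d$. If $W\equiv0$ for all $\lambda$, one root field annihilates both $P$ and $\tilde P$. On its integral curves $P=(L_{\nu\tau}-\kappa L_\tau)\partial_\gamma F$, and likewise for $\tilde P$. So they satisfy \eqref{wall}, with some constants $\eta,\tilde\eta$. This contradicts Lemma \ref{forward} once we know that such a germ lies on a closed analytic curve.

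Put $Y=\tilde\eta\tu\nabla u-\eta u\nabla\tu$ and $J=\det(\nabla u,\nabla\tu)$. On the germ $Y\cdot\nu=0$ and $Y\cdot\tau=\pm J$, so $Y\cdot Y-J^2=0$. For real $x\to\infty$ this function tends to $-k^2(\eta+\tilde\eta)^2$. If $\tilde\eta=-\eta$, it equals
\[
-k^2(\e-\bar\e)^2\big(\eta^2|\omega-d|^2+k^2\det(d,\omega)^2\big)+O(r^{-2}),
\]
where $\e-\bar\e$ oscillates with amplitude of order $r^{-1/2}$. In neither case is it identically zero.
\end{proof}

We use this $W$ for the rest of the section.

\begin{prop}\label{flat2}
A moving carrier has straight fibres and satisfies \eqref{mirror}.
\end{prop}

\begin{proof}
In case (I), $\kappa\,\tau\cdot d=0$, so the fibres are straight. In case (II), use Lemma \ref{hartogs} to choose a point of $Z'$ with $r\in\Lambda_\rho$, $\omega$ almost real and $c\ne0$. Proposition \ref{key} gives a point of $Z'$ in the region of Lemma \ref{forward}. That lemma applies to the fibres through all nearby generic points, so again the fibres are straight.

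Now take a generic $(x,d)\in Z'$ with $x$ close to $(r_0,0)$, where $r_0>0$ is large. Let $\tau=(\cos\gamma,\sin\gamma)$, $\gamma\in\C$, be the direction of the fibre. With $x_\pm=x_1\pm ix_2$,
\[
(x+t\tau-p)\cdot(x+t\tau-p)=(x_+-p_++te^{i\gamma})(x_--p_-+te^{-i\gamma}).
\]
After replacing $\tau$ by $-\tau$ if necessary, both factors have positive real part for all $t\ge0$. So \eqref{rep} continues along this half-line, and becomes the radiating solution in the frame $(x;\tau,\nu)$. On the half-line,
\[
(ik\,\nu\cdot d+\eta)u^i+(\partial_\nu+\eta)s=0 .
\]
The first term is a pure exponential in $t$. Lemma \ref{ray} therefore forces $\eta=-ik\,\nu\cdot d$ and makes $(\partial_\nu+\eta)s$ odd. This is \eqref{mirror}.
\end{proof}

\subsection{The boundary of a competitor does not move}

\begin{prop}\label{fix2}
There is a countable family $\mathcal H$ of meromorphic functions on $Q$ such that the following holds for almost every $d$. If a competitor $(K',\eta)$ has a nonempty regular part, there is $h\in\mathcal H$ with $h(d)=\eta$ such that
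\begin{equation}\label{fixed}
\partial_\nu u(\cdot,d')+h(d')u(\cdot,d')=0
\end{equation}
on the regular part, for all $d'$ that are not poles of $h$.
\end{prop}

\begin{proof}
On a fixed carrier, $-\partial_\nu u/u$ is a meromorphic function of the direction alone, up to the sign of $\nu$. Let $\mathcal H$ consist of these functions. Different members take different finite values at almost every $d$. By \eqref{cover} and continuity, it suffices to show that for almost every $d$ no competitor has a wall in a moving carrier.

Suppose the contrary. Such a wall is a segment of a mirror $\Pi$. A moving carrier contains a piece of a given line in only countably many fibres, so uncountably many lines $\Pi$ occur.

Consider the closed disks, possibly points, to whose exterior $s(\cdot,d)$ continues. By Lemma \ref{cont} they do not depend on $d$. Given two of them, $s$ continues to the exterior of their intersection, and $s$ is not entire. So there is a unique smallest disk $D$; call its centre $O$. The Hankel series shows that a radiating solution continues to $|x|>a$ if and only if its pattern, as a function of the complex angle $\varphi$, is $O(\exp(\frac12ka'e^{|\Im\varphi|}))$ for all $a'>a$. Multiplying the pattern by $\nu\cdot(\omega-d)$ does not affect this condition, whatever the origin. So $D$ is also the smallest disk for $w=(\partial_\nu-ik\,\nu\cdot d)s$. Since $w$ is odd, $O\in\Pi$.

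Let $T\subset\partial D$ be the set of points across which $s(\cdot,d)$ does not continue. It is closed, nonempty and independent of $d$. Off $\Pi$, the vector $\nu$ is transversal to $\partial D$. Integration along $\nu$ shows that $s$ continues across such a point exactly when $w$ does. Thus $T$ is symmetric in infinitely many lines, and $T=\partial D$. It follows that the exterior of a competitor is disjoint from $D$.

Take the maximal segment of $\partial K'\cap\Pi$ containing our wall, and its endpoint $x_1$ farthest from $O$. Then $x_1\notin D$, so near $x_1$ the curve $\partial K'$ is a wall. We may assume $W(\cdot,d)\not\equiv0$. Just beyond $x_1$, the curve is then an analytic half-branch of $\{W(\cdot,d)=0\}$. It is not straight, by maximality. By \eqref{cover} and Proposition \ref{flat2}, it lies in the curve $Z_0$ of a fixed carrier. So $\Pi$ is a tangent line of $Z_0$ through $O$. An irreducible curve that is not straight has only countably many such tangents. Hence only countably many lines $\Pi$ occur, a contradiction.
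\end{proof}

\section{Analysis of sound-hard walls in space}\label{S5}

In this section $n=3$, so $\nabla u$ and $\nabla\tu$ are tangent to every carrier. In a frame $(y,z)\in\C^2\times\C$, \eqref{rep} gives, for bounded $y$ and large $|z|$, a convergent expansion
\begin{equation}\label{exp3}
s=e^{ikz}\sum_{j\ge0}v_j(y)z^{-j-1},\qquad\Delta v_j=2ikj\,v_{j-1}-j(j-1)v_{j-2},
\end{equation}
with polynomials $v_j$. If the $z$-axis has direction $d$, then $v_0=A(d,d)$, and $v_1-\frac12ikv_0\,y\cdot y$ is affine.

\subsection{Classification of moving carriers}

\begin{lem}\label{noII}
Case \textup{(II)} does not occur.
\end{lem}

\begin{proof}
\emph{Step 1: the structure of $Z'$ near the forward direction.} Let $d$ vary in a small neighbourhood $\mathcal U\subset Q$ of a real direction, and use a holomorphically varying frame with $z=x\cdot d$. Let $\mathcal F=\{d\in\mathcal U,\ |z|>\rho_0,\ |y|<\delta'|z|\}$, with $\rho_0$ large and $\delta'$ small. The fields $V=\nabla u/u_z$ and $\tilde V=\nabla\tu/\tu_z$ are tangent to $Z'$.

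For bounded $y$, the trajectories of $V$ solve an equation $dy/dz=O(z^{-2})$ that is regular in the variable $1/z$ at $0$. So $Y=\lim_{z\to\infty}y$ is a holomorphic coordinate. For bounded $Y$ and large $|z|$, $Z'$ is a cylinder $\{Y\in\Gamma_d\}$, where $\Gamma\subset\C^2\times\mathcal U$ is a hypersurface or empty. By \eqref{exp3}, $z^2(V-\tilde V)$ is holomorphic at $z=\infty$, where it equals
\[
\big(A(d,d)-\overline{A(\bar d,\bar d)}\big)\,(y-y_0(d))\cdot\nabla_y
\]
for some $y_0(d)$. The first factor is nonzero by Lemma \ref{basic}(d). Hence $\Gamma_d$ is a cone with vertex $y_0(d)$. Shrink $\mathcal U$ about a generic real direction $d_0$. Then $\Gamma_d$ consists of finitely many distinct lines with holomorphic normals $\ell_j(d)\perp d$, each isotropic either everywhere or nowhere on $\mathcal U$.

Next we extend this description to all of $\mathcal F$. By \eqref{asym}, $V=\partial_z+O(|z|^{-2}(1+|y|))$ where $\Im g\le1$, and the same holds for $\tilde V$ where $\Im g\ge-1$. Glue $zV$ and $z\tilde V$ by a smooth partition of unity. The forward real flow of the resulting field preserves $\mathcal F$, $Z'$ and the regular part of $Z'$. It sends $z$ to infinity and moves $y$ by $O(1)$ in total. So a regular point ends up over exactly one of the lines, and that line is a locally constant function of the point. Consequently each irreducible component of $Z'\cap\mathcal F$ satisfies
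\begin{equation}\label{sheet}
\ell_j(d)\cdot\omega=O(1/r)\quad\text{for a single index }j .
\end{equation}

\emph{Step 2: the rulings.} Rotate so that $d_0=(0,0,1)$, and write
\[
d_1+id_2=\frac{2\alpha}{1+\alpha\beta},\qquad d_1-id_2=\frac{2\beta}{1+\alpha\beta},\qquad d_3=\frac{1-\alpha\beta}{1+\alpha\beta}.
\]
Let $(\alpha',\beta')$ be the coordinates of $\omega$. Then
\[
1-\omega\cdot d=\frac{2(\alpha-\alpha')(\beta-\beta')}{(1+\alpha\beta)(1+\alpha'\beta')}.
\]
For fixed $\alpha$, $d$ runs over a line with affine parameter $\beta/(1+\alpha\beta)\in\C$. With $a$ small and $\rho_1$ large, take as base
\[
B=\{|r|>\rho_1,\ |\alpha'|<a/2,\ |\beta'|<a/2,\ |\alpha|<a\}.
\]
If $\ell_j$ is parallel to the isotropic vector $\partial_\alpha d$, then \eqref{sheet} reads $\beta-\beta'=O(1/r)$. Over $B$, the components of this type stay away from the boundary of $\mathcal F$. So they form a closed analytic subset $Z_1$ of $B\times\C$, possibly empty. For every other $j$ we have $\ell_j\cdot\partial_\alpha d\ne0$. The other components therefore contain no points at which $|\alpha-\alpha'|>a/4$, $|\beta-\beta'|$ is small and $|r|$ is large.

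Let $Z''$ be any irreducible component of $Z'$ over $B$. By Lemma \ref{hartogs} it has a point with $|\alpha-\alpha'|>a/4$, $c\ne0$ and $r\in\Lambda_\rho$, with $\rho$ as large as we please. Apply Proposition \ref{key} to a curve in $Z''$ through this point on which $\omega$ and $\alpha$ are constant. We obtain a point of $Z''$ at which $|\beta-\beta'|$ is as small as we please. Near it $Z'$ coincides with $Z_1$. Hence $Z''\subset Z_1$.

Thus $\beta-\beta'=O(1/r)$ on all of $Z'$ over $B$. Exchanging the rulings gives $\alpha-\alpha'=O(1/r)$ whenever $|\beta|<a$, and hence also on all of $Z'$ over $B$. So $Z'$ does not project densely to $B$. This contradicts Lemma \ref{hartogs}.
\end{proof}

\begin{prop}\label{flat3}
The fibres of a moving carrier are planar and parallel to $d$, and \eqref{mirror} holds.
\end{prop}

\begin{proof}
By Lemmas \ref{dich} and \ref{noII}, $N\cdot d=N\cdot\nabla s=0$ on $Z$. So the fibres are cylinders parallel to $d$. We first find a generator that reaches infinity.

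Take $x=r\omega$ with $|r|$ large and $Z'_x\ne\emptyset$, and an irreducible closed curve in $Z'_x\subset Q$. In an orthonormal basis with third vector $\omega$, put $d_\pm=d_1\pm id_2$, so that $d_+d_-=1-(\omega\cdot d)^2$. If $|d_+|>|d_-|$ on the whole curve, then $d_+$ is proper and has no zeros, contrary to the minimum principle. The reverse inequality is excluded in the same way. So $|d_+|=|d_-|$ somewhere, and there $|d|<C(1+|\omega\cdot d|)$. Pass to a nearby generic point of $Z'$, with $N\cdot N\neq0$ and $A(d,d)\ne0$. Choose the sign with $\Re(\pm\omega\cdot d)\ge0$. For $t\ge0$,
\[
(x\pm trd-p)\cdot(x\pm trd-p)=r^2(t^2\pm2t\,\omega\cdot d+1)(1+O(1/r)).
\]
Thus $s$ continues along this half-line and acquires the expansion \eqref{exp3}, with $z$-axis in the direction $\pm d$. There the fibre contains a cylinder over an irreducible closed curve $\Gamma\subset\C^2$. All $\nabla v_j$ are tangent to $\Gamma$, and $\Gamma$ is not an isotropic line.

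Suppose that the sign is negative. We claim that $\Gamma$ has points where both $y_\pm=y_1\pm iy_2$ are arbitrarily large. Otherwise, after relabelling, $y_-$ is a bounded finitely-valued function of large $y_+$. So $\Gamma$ has a Puiseux branch with $y_+\to\infty$ and $y_-\to y^0$. By \eqref{exp3}, the first non-constant $v_j$ has the form $b\,y_+y_-+f_1(y_+)+f_2(y_-)$, with polynomials $f_1,f_2$. Tangency gives
\[
\big(b\,y_++f_2'(y_-)\big)\frac{dy_-}{dy_+}=b\,y_-+f_1'(y_+).
\]
The left side tends to zero, so $f_1'\equiv-by^0$. Now $y_--y^0$ is asymptotic to a nonzero multiple of $y_+^{-q}$ with $q>0$. Comparing leading terms gives $-qb=b$, so $b=0$. Then $f_1'=f_2'=0$, which is absurd. This proves the claim.

On a generator with both $y_\pm$ large, the singularities of \eqref{rep} form two separated clusters near $z=\pm i\sqrt{y_+y_-}$. Passing between them along $z\in\sqrt{y_+y_-}\,\R$ takes us from the branch with root asymptotic to $z$ to the one with root asymptotic to $-z$. So we may assume that the sign is positive.

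Then $v_0\ne0$, and $\nabla v_1$ is a nonzero multiple of $y-y^*$ for some $y^*$. Hence $\Gamma$ is a line. The normal derivative of $s$ vanishes on the corresponding plane, so $s$ is even about it in an adapted frame. This gives \eqref{mirror}.
\end{proof}

In the rest of this section mirrors are understood to be parallel to $d$. They are the planes parallel to $d$ about which $u(\cdot,d)$ is even near infinity. A wall is \emph{fixed} if it is a wall for every direction.

\begin{lem}\label{W3}
For almost every $d$, each wall has a dense open subset made of fixed walls and pieces of mirrors.
\end{lem}

\begin{proof}
The function $W=\det(\nabla u,\nabla\tu,[\nabla u,\nabla\tu])$, formed with the Lie bracket, vanishes on every wall. If $W\not\equiv0$, we are done by \eqref{cover} and Proposition \ref{flat3}.

Suppose $W\equiv0$, and fix a real $d$ as the $z$-direction. Let $W_{jl}$ be the part of $W$ of degree $j$ in $s$ and degree $l$ in $\ts$. It is $E^{l-j}$ times a function holomorphic in $1/r$ at $0$. The powers of $E$ are linearly independent over such functions, and $W_{10}=0$ identically. Hence $W_{20}=W_{21}=0$.

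The equation $W_{20}=0$ says that the direction of $\nabla_ys$ is independent of $z$. By \eqref{exp3} it is the direction of $y-y^*$, for some $y^*\in\C^2$. So $s$ is independent of the azimuth $\varphi$ about the axis $y=y^*$. Put $\chi=\nabla\ts\cdot\nabla\varphi$ and $T=\nabla e^{-ikz}$. For generic $\omega$ we have $[\nabla s,T]=\lambda T$ modulo $\nabla s$, with $\lambda=k^2(\omega\cdot d+O(1/r))s$. The equation $W_{21}=0$ becomes $\nabla s\cdot\nabla\chi=\lambda\chi$. But $\chi$ is $e^{-ikr}$ times a convergent series in $1/r$, so $\nabla s\cdot\nabla\chi=k^2(1+O(1/r))s\chi$. Hence $\chi\equiv0$. Since $\nabla_y\ts$ is parallel to $y-\overline{y^*}$, the point $y^*$ is real.

Thus $u(\cdot,d)$ is axially symmetric and its meridian planes are mirrors. Where $\nabla u\times\nabla\tu\ne0$, a wall lies in a meridian plane. To the rest of the wall apply \eqref{cover} and Proposition \ref{flat3}, with $W$ replaced by a nonzero component of $\nabla u\times\nabla\tu$. Such a component exists, because this vector equals $k^2(\bar\e-\e)\,d\times\omega+O(r^{-2})$ for real $x$.
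\end{proof}

\subsection{The boundary of a competitor does not move}

\begin{prop}\label{fix3}
For almost every $d$, the regular part of every competitor satisfies \eqref{fixed} with $h\equiv0$.
\end{prop}

\begin{proof}
Discard the null set of directions parallel to some planar piece of $\partial K$. Let $\Pi$ be a mirror for $d$. The reflection $K''$ of $K$ has the same far-field pattern as $K$. If $K''\ne K$, then $\partial K''$ contains a wall in $G$. This wall has no fixed piece, by Lemma \ref{basic}(a), and no planar piece parallel to $d$. That contradicts Lemma \ref{W3}. So $K$ is symmetric about $\Pi$.

If $K$ has finitely many symmetry planes, almost no $d$ has a mirror, and we are done. Otherwise the compact symmetry group of $K$ is infinite. For almost every $d$, each mirror then contains an axis of rotational invariance of $K$. For the rotations $R_t$ about it, $u(R_tx,R_td')$ is independent of $t$. This persists locally on $X$ by analytic continuation. Hence small rotations map fixed walls to fixed walls. By Lemma \ref{basic}(a), all fixed walls lie in a proper analytic subset of $X$. So they are tangent to the orbits.

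Suppose that $\partial K'\cap\Pi$ has interior in $\Pi$. Let $x_1$ be a boundary point of this interior, off the axis. The orbit through $x_1$ is normal to $\partial K'$. So a small rotation $R_t$ moves a neighbourhood of $x_1$ into $G'$, and $u(R_tx,R_td)$ continues the total field across $x_1$. Near $x_1$, the surface $\partial K'$ is thus a wall transversal to the orbits, and has no fixed piece. By Lemma \ref{W3} it is planar on a dense set, hence planar, since it is $C^2$. This contradicts the choice of $x_1$. So fixed walls are dense in the regular part, and continuity finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{T1}}

The first lemma replaces a family of competitors by one obstacle. It holds in both dimensions.

\begin{lem}\label{union}
Let $(K_d,\eta_d)$ be a competitor for each $d$ in a non-null set $S$. There is a non-null set $S'\subset S$ such that $K^*=\bigcup_{d\in S'}K_d$ is a Lipschitz obstacle and $u^\infty_{K^*,\eta_d}(\cdot,d)=A(\cdot,d)$ for all $d\in S'$.
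\end{lem}

\begin{proof}
Discard the exceptional directions of Propositions \ref{fix2} and \ref{fix3}. By a countable decomposition of $S$, we may assume that the following data are the same for all $d\in S$. The space is covered by open sets $U^-\subset K_d$ and $U^+\subset G_d$, and by finitely many coordinate cylinders. In each cylinder $K_d=\{x_n<f_d(x')\}$, where the $f_d$ are bounded in $C^2$ and their graphs stay in the middle half. The set $U^+$ is connected, and contains the exterior of a ball and the top parts of the cylinders. Then any union of the $K_d$ is a Lipschitz obstacle, described by $f^*=\sup f_d$. Also each $G_d\cap G_{d'}$ is connected, so the lifts of $G_d$ and $G_{d'}$ agree on it.

If one obstacle occurs for a non-null set of $d$, take that set as $S'$. Otherwise discard those $d$ for which $K_d$ is contained in all the others. Each remaining $\partial K_d$ meets some $G_{d'}$, so its regular part is nonempty. Choose a non-null $S'$ on which the function $h$ in \eqref{fixed} is the same.

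Fix $d\in S'$. For $d'\in S'$, the set $\partial K_{d'}\cap G_d$ lies in the regular part of $\partial K_{d'}$. So $u(\cdot,d)$ satisfies the boundary condition on it with impedance $h(d)=\eta_d$. If $f^*$ is differentiable at $x'$ and $f_{d_j}(x')\to f^*(x')$, the $C^2$ bound gives $\nabla f_{d_j}(x')\to\nabla f^*(x')$. Hence the boundary condition holds almost everywhere on $\partial K^*\cap G_d$. It also holds almost everywhere on $\partial K^*\cap\partial K_d$. Since $u(\cdot,d)\in C^1(\overline{G_d})$, it solves \eqref{direct} for $(K^*,\eta_d)$.
\end{proof}

It remains to deal with an impedance that varies with $d$. Write $H_K(e)=\sup_{x\in K}x\cdot e$.

\begin{prop}\label{hull}
Let $n=2$ and let $K^*$ be a Lipschitz obstacle. Suppose that for uncountably many $d\in\Sp^1$ there is $\eta_d$ with $\Im\eta_d\ge0$ and $u^\infty_{K^*,\eta_d}(\cdot,d)=A(\cdot,d)$. Then $H_{K^*}=H_K$.
\end{prop}

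\begin{proof}
\emph{Step 1: continuation of the impedance.} Let $\mathcal N$ send the normal derivative of a radiating solution on $\partial K^*$ to minus its trace. It maps $L^2(\partial K^*)$ into $H^{1/2}$, so it lies in the Schatten class $\mathfrak S_3$. The trace $\phi$ of the scattered field $s^*$ of $(K^*,\eta)$ satisfies
\begin{equation}\label{ntd}
(I-\eta\mathcal N)\phi=\mathcal N(\partial_\nu+\eta)u^i .
\end{equation}
The operator is invertible for $\eta$ outside a discrete set $P\subset\{\Im\eta<0\}$. The pairs $(d,\eta)\in Q\times(\C\setminus P)$ for which $s^*$ has pattern $A(\cdot,d)$ form an uncountable analytic set. Each $d$ has at most one $\eta$, by uniqueness in the Cauchy problem. So the set has an irreducible component that is the graph of a holomorphic function $\eta(d)$ on a domain $U\subset Q$.

This function extends meromorphically to $Q$. That is clear if it is constant; otherwise we use Rad\'o's argument. Near a point of $\partial U$, the function $1/\eta$ is bounded, and its boundary cluster values lie in the countable spectrum of $\mathcal N$. Take a subharmonic $\psi\not\equiv-\infty$ equal to $-\infty$ on this spectrum. Extended by $-\infty$ outside $U$, the function $\psi(1/\eta)$ is subharmonic. So the complement of $U$ is locally polar, and $1/\eta$ extends across it. The equality of patterns now holds for all $d$ outside a discrete set.

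Suppose $H_{K^*}(e)\ne H_K(e)$ for a unit vector $e$. Write $d=(\cos\theta,\sin\theta)$, and choose a real $\theta_0$ with $\Im d=-e\sinh t$ on the ray $\theta=\theta_0+it$. On this ray $|u^i|=e^{k\,x\cdot e\sinh t}$.

\emph{Step 2: the case $H_{K^*}(e)>H_K(e)$.} Let $x_0$ be an extreme point of the closed convex hull of $K^*$ with $x_0\cdot e=H_{K^*}(e)$. Near $x_0$ the two total fields agree outside $K^*$, and $|s|+|\nabla s|=o(|u^i|)$ as $t\to\infty$. Along a sequence of $t$, the boundary condition gives
\[
ik\,\nu(x)\cdot d+\eta(d)=o(1+|\eta(d)|)
\]
for almost every $x\in\partial K^*$ near $x_0$. The limit of $d/|d|$ has linearly independent real and imaginary parts. So $\nu$ is constant near $x_0$, which is impossible at an extreme point.

\emph{Step 3: the case $H_K(e)>H_{K^*}(e)$.} Choose the analogous extreme point for $K$, and a short arc $\gamma\subset\partial K$ about it. On $\gamma$,
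\begin{equation}\label{ongamma}
(\partial_\nu+\eta_0)s^*=-(ik\,\nu\cdot d+\eta_0)u^i .
\end{equation}
Put $b=\|u^i\|_{C^1(\overline{K^*})}$. For $\theta$ in a narrow half-strip about the ray, $|u^i|\ge e^{c|d|}b$ on $\gamma$, where $c$ denotes small positive constants. The pattern of $s^*$ and its $C^1$ norm near $\gamma$ are bounded by $C\|\phi\|_{L^2}$. This follows from Green's formula and the $L^2$ regularity of normal derivatives in the Dirichlet problem \cite[Theorem 4.24]{McL}. So \eqref{ongamma} gives $\|\phi\|\ge e^{c|d|}b$. The flux identity $\Im\int_{\partial K^*}\bar\phi\,\partial_\nu s^*=k\|A(\cdot,d)\|^2$ now yields
\[
|\Im\eta|\le C+e^{-c|d|}|\eta| .
\]
For each $\epsilon>0$, $\eta$ therefore maps the far end of the half-strip into the simply connected domain $|\Im\eta|<C'+\epsilon|\Re\eta|$. The Schwarz and Koebe theorems give $|d\eta/d\theta|\le C(1+\epsilon|\eta|)$ on the ray, with $C$ independent of $\epsilon$. Hence $\eta=O(|d|^{1/10})$ there.

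Carleman's inequality \cite[XI.9]{DS} bounds both $\det_3(I-\eta\mathcal N)$ and its product with $(I-\eta\mathcal N)^{-1}$ by $e^{C(1+|\eta|^3)}$. By Hadamard's minimum modulus theorem, $\|(I-\eta\mathcal N)^{-1}\|\le e^{|\eta|^4}$ on a sequence of circles about $0$ with radii tending to infinity. By \eqref{ntd}, this norm is at least $e^{c|d|}$ along the ray. So for large $t$, $\eta(d)$ meets none of the circles, and is bounded.

Take a sequence $t\to\infty$ along which $\eta(d)$ converges. Near the limit, the resolvent is a bounded operator plus one with range in a fixed finite-dimensional space. So the right side of \eqref{ongamma} lies within $O(b)$ of a fixed finite-dimensional subspace of $C(\gamma)$. The function $x\cdot e$ takes infinitely many values on $\gamma$. Hence some nontrivial combination of evaluations, at points with distinct values of $x\cdot e$, annihilates this subspace. When it is applied to the right side of \eqref{ongamma}, the highest point with a nonzero coefficient dominates, and the result is not $O(b)$. This is a contradiction.
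\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that competitors $(K_d,\eta_d)$ exist for all $d$ in a non-null set $S$. After shrinking $S$, one of two cases occurs.

\emph{Case 1: $\eta_d=\eta_0$ on $S$.} Then $K_d\ne K$. Shrinking $S$ again, we find a ball that lies in $K_d\setminus K$ for all $d\in S$, or in $K\setminus K_d$ for all $d\in S$. The obstacle $K^*$ of Lemma \ref{union} then differs from $K$. This contradicts Lemma \ref{basic}(b).

\emph{Case 2: $\eta_d\ne\eta_0$ on $S$.} Fix an extreme point $x_0$ of the closed convex hull of $K$. If $H_{K_d}=H_K$, then $x_0$ lies on both boundaries, with the same normal. The total fields agree outside the hull and are $C^1$ up to $x_0$, so $(\eta_d-\eta_0)u(x_0,d)=0$. By Lemma \ref{basic}(c), this happens for only finitely many $d$.

Shrinking $S$, we therefore find a unit vector $e$ and a number $a$ strictly between $H_K(e)$ and $H_{K_d}(e)$ for all $d\in S$. The obstacle $K^*$ of Lemma \ref{union} has $H_{K^*}(e)\ne H_K(e)$. This contradicts Proposition \ref{hull}.
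\end{proof}

\section{Proof of Theorem \ref{T2}}

Suppose that sound-hard competitors $K_d\ne K$ exist for a non-null set of directions. Pass to a non-null subset on which one ball lies in every $K_d\setminus K$, or in every $K\setminus K_d$. Lemma \ref{union}, which for $n=3$ rests on Proposition \ref{fix3}, gives a sound-hard Lipschitz obstacle $K^*\ne K$. It has the far-field patterns of $K$ for a non-null set of directions, contrary to Lemma \ref{basic}(b). \qed

\end{document}
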